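\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\HH{\mathcal{H}}


\begin{document}

\title{Broken lines and the cubic Hecke algebra on 5 strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Marin's theorem that the cubic Hecke algebra on 5 strands, the generic Hecke algebra of $G_{32}$, is free of rank 155,520. A basis is formed by paths made of two straight segments in the reflection representation. The proof uses neither braid words nor a computer, and it applies unchanged to every complex reflection group.
\end{abstract}

\maketitle

\section{Introduction}

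Let $B_n$ be the braid group on $n$ strands, with Artin generators $s_1,\dots,s_{n-1}$. By a theorem of Coxeter dating from 1957 \cite{COX}, the relations $s_i^3=1$ turn $B_n$ into a finite group precisely when $n\leq 5$. For $n=3,4,5$ one obtains the complex reflection groups $G_4$, $G_{25}$, $G_{32}$ of the Shephard--Todd list, of orders $24$, $648$ and $155{,}520$.

Brou\'e, Malle and Rouquier \cite{BMR} attached in 1998 a generic Hecke algebra to every complex reflection group $W$, and predicted that it is a free module of rank $|W|$. For Coxeter's three groups this is the cubic Hecke algebra
$$
A_n=RB_n/(s_i^3-as_i^2-bs_i-c),\qquad R=\Z[a,b,c,c^{-1}].
$$
The case $n=5$ was settled by Marin \cite{M5}. Our purpose is to give a short proof of his result.

\begin{theorem}[Marin]\label{main}
The generic Hecke algebra $A_5$ of $G_{32}$ has a spanning set of $155{,}520$ elements over $R$. It is a free $R$-module of that rank, and over an algebraic closure of the fraction field of $R$ it is isomorphic to the group algebra of $G_{32}$.
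\end{theorem}

Marin decomposes $A_3$, $A_4$ and $A_5$ in turn as bimodules, through a long sequence of calculations on braid words. The only other proof we know is the recent one of Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP}, who complete a coset table by computer for each exceptional group. The freeness conjecture as a whole has been established case by case. Besides the classical case of Coxeter groups and the groups above, it was proved
\begin{itemize}
\item for the infinite series in \cite{AK,BM,AR};
\item for the exceptional groups of rank 2 in \cite{CH1,CH2,M20,TS};
\item for the other exceptional groups in \cite{M26,MP}.
\end{itemize}
Without using the classification, Losev \cite{LOS} showed that every complex specialization of the Hecke algebra has a largest finite-dimensional quotient, of dimension $|W|$. This does not bound the algebra itself, and does not extend to positive characteristic (see \cite{ET}).

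Our argument uses no special feature of $G_{32}$, so we state its outcome in general. Let $W$ be a complex reflection group acting on $V$, let $X\subset V$ be the complement of the reflecting hyperplanes, and let $B=\pi_1(X/W,x_0)$ with $x_0\in X$. Choose a point $y$ such that all the segments $[y,wx_0]$, $w\in W$, lie in $X$; almost every point will do. Let $b_w\in B$ be the class of the broken line
$$
x_0\longrightarrow wy\longrightarrow wx_0 .
$$
Then $b_1=1$, and $b_w$ maps to $w$ in $W$.

\begin{theorem}\label{general}
For every complex reflection group $W$, the elements $b_w$, $w\in W$, form a basis of the generic Hecke algebra of $W$.
\end{theorem}

A suitable choice of $y$ also yields the finer freeness statements of \cite{M5}.

\begin{theorem}\label{tower}{\ }
\begin{itemize}
\item The algebras $A_3$, $A_4$, $A_5$ are free over $R$, of ranks $24$, $648$, $155{,}520$.
\item For $n=3,4,5$, the algebra $A_n$ is free as a left and as a right $A_{n-1}$-module, of rank $8$, $27$, $240$ respectively.
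\item The algebra $A_4$ is free of rank $72$, on either side, over $\langle s_1,s_3\rangle\simeq A_2\otimes_R A_2$.
\end{itemize}
In each case there is a basis made of braids, containing $1$, which maps bijectively onto the finite group or onto a set of representatives of the relevant cosets.
\end{theorem}

\begin{corollary}
The natural morphisms $A_2\to A_3\to A_4\to A_5$ are injective.
\end{corollary}

Here is the idea. We show that the span of the segments joining the orbit $Wx_0$ to $y$ does not change when $y$ moves. When the segment issued from $\xi\in Wx_0$ sweeps across a hyperplane, the Hecke relation expresses its jump through paths that start at other points of the orbit and have a corner on the hyperplane. Cutting the corner shortens them. One therefore expects the jump to involve only segments issued from points closer to $y$ than $\xi$. This is lemma \ref{crucial}. To prove it we take a limit of counterexamples on the unit sphere, and apply induction on the rank to the stabilizer of the limit point. The Hecke relation itself is used only in rank one.

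Several ingredients have precedents. Etingof and Rains \cite{ER1,ER2} obtained finite generation in rank 2 by using a polynomial relation to pass from one reduced word to another modulo shorter words. Allcock and Basak \cite{AB} use geodesic segments and shortening arguments to find generators of braid-like groups. The ordering of an orbit by real parts of scalar products, with triangular jumps across walls, is modelled on the Stokes filtrations of Deligne and Malgrange (see \cite{SAB}). We use no result from these works. We do quote three standard facts: Steinberg's theorem on stabilizers, the criterion of \cite{BMR} that turns a spanning set into a basis, and the identification of the braid group of $G_{32}$ with $B_5$. The last two are needed in \cite{M5} as well.

Section \ref{prelim} fixes the notation. In section \ref{overR} we state the key lemma and deduce theorem \ref{general}. Parabolic subalgebras are treated in section \ref{overpar}, and theorems \ref{main} and \ref{tower} in section \ref{cubic}. The key lemma is proved in section \ref{proofcrucial}. Section \ref{overpar} is not needed for theorem \ref{main}.

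\subsection{Perspectives}
We do not write the $b_w$ as words in the $s_i$, so the explicit bimodule decompositions of \cite{M5} are not recovered here. It would be interesting to know whether, for a good choice of $y$, the coefficient of $b_1$ is the canonical symmetrizing trace, whose existence is proved by computer for the exceptional groups in \cite{CCPP}.

\subsection{Applications}
Theorem \ref{general} proves the freeness conjecture over its original ring of definition without appeal to the classification. Theorem \ref{parabolic} below shows in addition that a Hecke algebra is free over each of its parabolic subalgebras. This was conjectured by Malle and Rouquier \cite{MR}; see \cite[\S 2.3]{CCPP} for a list of previously known cases.

\section{Preliminaries and notations}\label{prelim}

Let $V$ be a finite-dimensional Hermitian space. We write $x\cdot y$ for the \emph{real part} of the Hermitian product and $|x|$ for the norm. Balls are open. Let $W\subset U(V)$ be a finite group generated by pseudo-reflections, not necessarily irreducible. Its rank is the codimension of $V^W$. For a reflecting hyperplane $H$, let $\alpha_H$ be a linear form with kernel $H$, and let $e_H$ be the order of the cyclic group $W_H$ fixing $H$ pointwise. Steinberg's theorem \cite[Theorem 1.5]{ST} says that the stabilizer of a point $p\in V$ is generated by the $W_H$ with $p\in H$. In particular $W$ acts freely on the complement $X$ of the hyperplanes.

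Paths are composed from left to right. A path in $X$ from $x_0$ to $wx_0$ defines an element of $B=\pi_1(X/W,x_0)$, whose image in $W$ is $w$. If $h\in H$ lies on no other hyperplane and $v\neq 0$ is small and orthogonal to $H$, the path $t\mapsto h+e^{2\pi it/e_H}v$, $0\leq t\leq 1$, becomes a loop in $X/W$. Joining such a loop to the base point gives a \emph{braided reflection} around $H$. The braided reflections around $H$ are all conjugate.

Let $R$ be a commutative ring. For each $H$ let $P_H\in R[T]$ be a monic polynomial of degree $e_H$ with invertible constant term, depending only on the $W$-orbit of $H$. The \emph{Hecke algebra} $\HH$ is the quotient of $RB$ by the relations $P_H(\sigma)=0$, for $\sigma$ a braided reflection around $H$. It is \emph{generic} if $R$ is obtained from $\Z$ by adjoining the non-leading coefficients of the $P_H$, as indeterminates, and the inverses of the constant terms. Every Hecke algebra is obtained from the generic one by base change.

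The following criterion comes from the monodromy construction of \cite[proof of Theorem 4.24]{BMR} and from Tits' deformation theorem. It is stated over our ring in \cite[Proposition 2.4]{M26}.

\begin{proposition}\label{criterion}
If the generic Hecke algebra $\HH$ is spanned over $R$ by $|W|$ elements, then these form a basis, and $\HH\otimes_R\overline F\simeq\overline FW$ for $\overline F$ an algebraic closure of the fraction field of $R$.
\end{proposition}

Let $p\in V$. Its stabilizer $W'$ is a reflection group whose hyperplanes are those through $p$, with the same groups $W_H$. We give it the same polynomials $P_H$, and write $X'$ for the complement of its hyperplanes. A ball $D$ centred at $p$ is \emph{small} if it meets only hyperplanes through $p$. Then $Y=D\cap X=D\cap X'$ is stable under $W'$.

\begin{lemma}\label{local}
The inclusion $Y/W'\to X'/W'$ is a homotopy equivalence. Each hyperplane through $p$ has a braided reflection that can be drawn in $Y$, and this loop is a braided reflection for both $W'$ and $W$.
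\end{lemma}

\begin{proof}
The homotheties of centre $p$ and positive ratio preserve $X'$ and commute with $W'$. So, if $D$ has radius $r$, the map $x\mapsto p+r(x-p)/(r+|x-p|)$ is an equivariant homotopy inverse of $Y\to X'$. For the second assertion, take $h\in H\cap D$ in the definition.
\end{proof}

We view a local system $L$ of $R$-modules on $X/W$ as a family of modules $L_x$, $x\in X$, with $L_{wx}=L_x$, together with transport isomorphisms along the paths in $X$. Transport depends only on the homotopy class of the path, and is unchanged when the path is moved by an element of $W$. \emph{We always identify the fibres over a ball contained in $X$ by transport inside that ball.} A \emph{subsystem} over an open set is a family of submodules preserved by transport in that set; equivalently, it is a locally constant family of submodules. We call $L$ a \emph{Hecke system} if $P_H$ annihilates the monodromy of the braided reflections around $H$, for every $H$.

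\section{The algebra $\HH$ as an $R$-module}\label{overR}

Fix a Hecke system $L$, a $W$-orbit $O\subset X$, and a submodule $N$ of the fibre common to the points of $O$. For $\xi\in O$ put
$$
\Omega_\xi=\{y\in V\ |\ [\xi,y]\subset X\}
=\{y\in V\ |\ \alpha_H(y)/\alpha_H(\xi)\notin\R_{\leq 0}\ \text{for all } H\}.
$$
This set is open, dense and star-shaped with respect to $\xi$. It is stable under $y\mapsto ty$ and $y\mapsto y+t\xi$ for $t>0$. The intersection $\Omega=\bigcap_{\xi\in O}\Omega_\xi$ is open, dense and $W$-stable.

For $y\in\Omega_\xi$, let $N_\xi(y)\subset L_y$ be the transport of $N$ along $[\xi,y]$. Since $\Omega_\xi$ is star-shaped, $N_\xi$ is a subsystem over $\Omega_\xi$. Moreover
\begin{equation}\label{equiv}
N_{w\xi}(wy)=N_\xi(y)\qquad(w\in W).
\end{equation}
For $I\subset O$ and $y\in\Omega$ we put $N_I(y)=\sum_{\xi\in I}N_\xi(y)$. Finally, for $x\in X$ and $\xi\in O$, let
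$$
I(x,\xi)=\{\xi\}\cup\{\eta\in O\ |\ x\cdot\eta>x\cdot\xi\}.
$$
As all points of $O$ have the same norm, this set consists of $\xi$ and of the points of $O$ strictly closer to $x$. We call the pair $(x,\xi)$ \emph{good} if
$$
N_\xi(y)\subset N_{I(x,\xi)}(y')\qquad\text{for all } y,y'\in\Omega \text{ close enough to } x,
$$
and \emph{bad} otherwise.

\begin{lemma}\label{easy}{\ }
\begin{enumerate}
\item If $x\in\Omega_\xi$, then $(x,\xi)$ is good.
\item If $(x,\xi)$ is good and $t>0$, then $(tx,\xi)$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), $N_\xi$ is constant near $x$. For (2), transport along the segments $[y,ty]$ identifies $L$ near $x$ with $L$ near $tx$. For $y\in\Omega$ this segment lies in $\Omega$, so it carries each $N_\eta(y)$ to $N_\eta(ty)$. Also $I(tx,\xi)=I(x,\xi)$.
\end{proof}

\begin{lemma}\label{glue}
Let $Y\subset X$ be open and $I\subset O$. Assume that $(x,\xi)$ is good and $I(x,\xi)\subset I$ for all $x\in Y$ and $\xi\in I$. Then there is a subsystem $K$ of $L$ over $Y$ with $K_y=N_I(y)$ for all $y\in Y\cap\Omega$. If $w\in W$ preserves $Y$ and $I$, then $K_{wx}=K_x$ for all $x\in Y$.
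\end{lemma}

\begin{proof}
Each $x\in Y$ is the centre of a ball $U\subset Y$ such that $N_I(y)\subset N_I(y')$ for all $y,y'\in U\cap\Omega$. By symmetry, $N_I$ is constant on $U\cap\Omega$. Let $K_x$ be its value. Since $\Omega$ is dense, $K$ takes this same value at every point of $U$, so it is a subsystem. The last assertion follows from (\ref{equiv}).
\end{proof}

The whole argument rests on the next statement, which is proved in section \ref{proofcrucial}.

\begin{lemma}\label{crucial}
For all $W$, $L$, $O$ and $N$ as above, every pair $(x,\xi)\in X\times O$ is good.
\end{lemma}

\begin{proof}[Proof of theorem \ref{general}]
Let $L$ be the local system with fibre $\HH$ at $x_0$, on which a loop $b\in B$ acts by right multiplication. It is a Hecke system. Take $O=Wx_0$ and $N=R\cdot 1$; the point $y$ of the theorem is then any point of $\Omega$.

By lemma \ref{crucial}, we may apply lemma \ref{glue} with $Y=X$ and $I=O$. The resulting subsystem $K$ is $W$-invariant, so it is a subsystem on $X/W$, and $K_{x_0}$ is a right ideal of $\HH$. Now transport $K_y=N_O(y)$ along $[y,x_0]$. The summand indexed by $w^{-1}x_0$ goes to $Rb$, where $b$ is the class of the path $w^{-1}x_0\to y\to x_0$. Moving this path by $w$ shows that $b=b_w$. Hence
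$$
K_{x_0}=\sum_{w\in W}Rb_w .
$$
This right ideal contains $b_1=1$, so it is equal to $\HH$. Proposition \ref{criterion} shows that the $b_w$ form a basis.
\end{proof}

By base change, the $b_w$ form a basis of every Hecke algebra of $W$, generic or not.

\section{The algebra $\HH$ as a module over a parabolic subalgebra}\label{overpar}

Let $p\in V$, and let $W'$, $X'$, $D$, $Y$ be as in lemma \ref{local}. Take $x_0\in Y$ and $O=Wx_0$. By that lemma, $B'=\pi_1(Y/W',x_0)$ is the braid group of $W'$, and the natural map $B'\to B$ induces a morphism $\HH'\to\HH$, where $\HH'$ is the Hecke algebra of $W'$ over $R$.

\begin{lemma}\label{cosets}
One can choose $y\in\Omega$ so that $b_w^{-1}b_{wv}$ lies in the image of $B'$ for all $w\in W$ and $v\in W'$.
\end{lemma}

\begin{proof}
If $p\notin H$, then $\alpha_H$ is a nonzero linear form on $V^{W'}$. So there is a point $p_1\in V^{W'}\cap D$ with $\alpha_H(p_1)/\alpha_H(\eta)\notin\R_{\leq 0}$ for all such $H$ and all $\eta\in O$. The same conditions hold throughout a ball $D_1\subset D$ centred at $p_1$. This ball is $W'$-stable. Take $y\in D_1\cap\Omega$.

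With $\eta=w^{-1}x_0$, the braid $b_w^{-1}b_{wv}$ is the class of
$$
x_0\to y\to\eta\to vy\to vx_0 .
$$
The first and last segments lie in $Y$. The two middle ones lie in the convex hull $C$ of $\eta$ and $D_1$, which meets only hyperplanes through $p$. The homotheties of centre $p_1$ and ratio $t\in(0,1]$ therefore map $C\cap X$ into itself, and $D_1\cap X$ into itself. For small $t$ they carry the two middle segments into $D_1$. So the middle part is homotopic in $X$, with fixed ends, to a path in $D_1\cap X\subset Y$.
\end{proof}

\begin{theorem}\label{parabolic}
Let $y$ be as in lemma \ref{cosets}, and let $S\ni 1$ be a set of representatives of $W/W'$. Then $(b_w)_{w\in S}$ is a basis of $\HH$ as a right $\HH'$-module, and $(b_w^{-1})_{w\in S}$ is a basis of $\HH$ as a left $\HH'$-module. In particular $\HH'\to\HH$ is injective.
\end{theorem}

\begin{proof}
By theorem \ref{general} and lemma \ref{cosets}, the map $(\HH')^S\to\HH$, $(h_w)\mapsto\sum b_wh_w$, is onto. As in the introduction of \cite{M5}, we conclude by counting: both sides are free of rank $|W|$ over $R$, so the map is bijective. The left-hand version follows, because $b\mapsto b^{-1}$ induces an anti-isomorphism onto $\HH$ from the Hecke algebra defined by the polynomials $P_H(0)^{-1}T^{e_H}P_H(T^{-1})$, and likewise for $\HH'$.
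\end{proof}

\section{The algebra $A_5$}\label{cubic}

Let $n=3,4,5$ and, accordingly, $W=G_4,G_{25},G_{32}$. All the $e_H$ are equal to $3$. By Orlik and Solomon \cite{OS}, the variety $V/W$ is isomorphic to the space of monic complex polynomials of degree $n$ whose roots have sum zero, in such a way that $X/W$ corresponds to the polynomials with simple roots. Thus $B=B_n$. The braided reflections are the small positive loops around the discriminant, that is, the conjugates of the $s_i$ (see also \cite[Theorem 2.27]{BMR}). The generic Hecke algebra of $W$ is therefore $A_n$.

Theorem \ref{general} and proposition \ref{criterion} now give theorem \ref{main} and the first item of theorem \ref{tower}.

For the other items, note that $B'$ is the local fundamental group of the complement of the discriminant at the image of $p$. Choose $p$ above a polynomial with a root of multiplicity exactly $n-1$. Then $B'\to B$ is, up to conjugation, the standard inclusion $B_{n-1}\subset B_n$, and $\HH'=A_{n-1}$. The group $W'$ is $\Z/3\Z$, $G_4$ or $G_{25}$, of index $8$, $27$ or $240$. For $n=4$, a polynomial with two double roots gives instead $B'=\langle s_1,s_3\rangle\simeq\Z^2$ and $\HH'=A_2\otimes_RA_2$, with $W'$ of index $648/9=72$. Theorem \ref{parabolic} completes the proof of theorem \ref{tower} and of its corollary.

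\section{Proof of lemma \ref{crucial}}\label{proofcrucial}

We argue by induction on the rank of $W$, for all $L$, $O$ and $N$ at once. In rank $0$ we have $\Omega_\xi=V$, and lemma \ref{easy} (1) applies.

\subsection{Reduction to $V^W=0$}
Let $V_1$ be the orthogonal complement of $V^W$. We have $X=(X\cap V_1)\times V^W$, so $L$ is pulled back from a Hecke system on $(X\cap V_1)/W$. The projection onto $V_1$ maps $O$ bijectively onto an orbit, and the differences $\eta-\xi$ of points of $O$ lie in $V_1$. Hence $\Omega_\xi$, $N_\xi$ and $I(x,\xi)$ are all pulled back from $V_1$, and a pair is good as soon as its projection is. From now on we assume $V^W=0$.

\subsection{Rank one}
Here $X=\C^\times$, and $W$ is the group of $e$-th roots of unity. By lemma \ref{easy} (1) we may assume $x\in\R_{<0}\,\xi$, and then $I(x,\xi)=O$.

Let $y'\in\Omega$, and let $\sigma$ be the monodromy on $L_{y'}$ of $t\mapsto e^{2\pi it/e}y'$. A path from $O$ to $y'$ is determined up to homotopy by the total variation of the argument along it. The possible variations form a coset of $\frac{2\pi}{e}\Z$, and adding $2\pi/e$ composes the transport with $\sigma$. The $e$ segments $[\eta,y']$ realize the $e$ consecutive values lying in $(-\pi,\pi)$. So for some submodule $M\subset L_{y'}$ we have
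$$
N_O(y')=M+\sigma M+\dots+\sigma^{e-1}M,
$$
while the transport of $N$ along any path from $O$ to $y'$ is $\sigma^kM$ for some $k\in\Z$. Since $\sigma$ is annihilated by a monic polynomial of degree $e$ with invertible constant term, all the $\sigma^kM$ lie in $N_O(y')$. In particular $N_\xi(y)\subset N_O(y')$ for $y,y'\in\Omega$ close to $x$, and $(x,\xi)$ is good.

\subsection{An extremal limit of bad pairs}
Now let $\dim V\geq 2$, and suppose that there is a bad pair. Rescale the Hermitian product so that the points of $O$ have norm $1$. Let $m$ be the supremum of $x\cdot\eta$ over the bad pairs $(x,\eta)$ with $|x|=1$. By lemma \ref{easy} (2) there are such pairs, and
\begin{equation}\label{above}
(x,\eta)\in X\times O \text{ is good whenever } x\cdot\eta>m|x|.
\end{equation}
As $O$ is finite and the unit sphere is compact, we can find $\xi\in O$ and unit vectors $x_k\in X$ converging to a point $p$, such that every $(x_k,\xi)$ is bad and $p\cdot\xi=m$. The point $p$ may lie on reflecting hyperplanes. We have $p\neq\xi$ by lemma \ref{easy} (1), since $\Omega_\xi$ is a neighbourhood of $\xi$.

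We claim that $p\neq-\xi$. Otherwise $m=-1$, so all the $x_k$ are equal to $-\xi$, and the pair $(-\xi,\xi)$ is bad. Let $U\subset X$ be a ball centred at $-\xi$, and let $Y$ be the complement in $U$ of the half-lines $\R_{<0}\,\eta$, $\eta\in O$. The open set $Y$ contains $U\cap\Omega$, and it is connected because $U$ has real dimension at least $4$. By (\ref{above}), lemma \ref{glue} applies to $Y$ with $I=O$, so $N_O$ is constant on $U\cap\Omega$. Since $I(-\xi,\xi)=O$, the pair $(-\xi,\xi)$ is good, a contradiction.

\subsection{Reduction to the stabilizer of $p$}
Let $W'$ be the stabilizer of $p$. Since $p\neq0$, its rank is smaller than that of $W$. The set
$$
J=\{\eta\in O\ |\ p\cdot\eta>m\}
$$
is $W'$-stable and does not contain $\xi$. By continuity, there is a small ball $D$ centred at $p$ such that
\begin{equation}\label{ball}
x\cdot\eta>m|x|\quad\text{and}\quad x\cdot\eta>x\cdot\eta'
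\qquad\text{for all } x\in D,\ \eta\in J,\ \eta'\in O\setminus J.
\end{equation}
Put $Y=D\cap X$. For $x\in Y$ and $\eta\in J$, the first inequality and (\ref{above}) show that $(x,\eta)$ is good, and the second shows that $I(x,\eta)\subset J$. Lemma \ref{glue} provides a $W'$-invariant subsystem $K$ over $Y$, equal to $N_J$ on $Y\cap\Omega$. The quotient
$$
L'=(L|_Y)/K
$$
is a local system on $Y/W'$. By lemma \ref{local} it extends to a Hecke system for $W'$ on $X'/W'$, still denoted $L'$. We write $\overline N_\eta(y)$ for the image of $N_\eta(y)$ in $L'_y$, for $y\in D\cap\Omega_\eta$.

It remains to choose an orbit and a submodule for $W'$. Fix $\eps>0$ such that $q=p+\eps\xi$ lies in $D$. We have
\begin{equation}\label{alpha}
\alpha_H(q)=\eps\,\alpha_H(\xi)\neq0\qquad\text{for every hyperplane $H$ through $p$,}
\end{equation}
so $q\in Y$. Since $p\neq\pm\xi$, the vector $q$ makes a strictly smaller angle with $\xi$ than $p$ does. Thus $(q,\xi)$ is good, by (\ref{above}). Moreover $I(q,\xi)\subset\{\xi\}\cup J$, because $q\cdot\eta>q\cdot\xi$ implies
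$$
p\cdot\eta-p\cdot\xi>\eps(1-\xi\cdot\eta)\geq0 .
$$
Hence there is a ball $U\subset Y$ centred at $q$, of radius $\rho$ say, such that $N_\xi(y)\subset N_\xi(y')+K_{y'}$ for all $y,y'\in U\cap\Omega$. By symmetry, $\overline N_\xi$ takes a constant value $N'\subset L'_q$ on $U\cap\Omega$. It takes the same value on all of $U\cap\Omega_\xi$, where it is locally constant and where $U\cap\Omega$ is dense.

We apply the constructions of section \ref{overR} to the group $W'$, the system $L'$, the orbit $W'q$ and the submodule $N'$, and mark the resulting objects with a prime. By (\ref{alpha}) we have $\Omega_\xi\subset\Omega'_q$, and therefore $\Omega\subset\Omega'$. We claim that
\begin{equation}\label{compare}
\overline N_{w\xi}(y)=N'_{wq}(y)\qquad\text{for all } w\in W' \text{ and all } y\in\Omega \text{ with } |y-p|<\rho .
\end{equation}
By (\ref{equiv}) it suffices to treat $w=1$. The point $z=y+\eps\xi$ lies in $\Omega_\xi$, and it lies in $U$ because $z-q=y-p$. At $z$, both $\overline N_\xi$ and $N'_q$ are equal to $N'$. Both are subsystems of $L'$ over $D\cap\Omega_\xi$, and this set contains the segment $[z,y]$. So they agree at $y$, as claimed.

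\subsection{Conclusion}
Take $x=x_k$ with $|x-p|<\rho$. By the induction hypothesis, $(x,q)$ is good for $W'$. Thus, for $y,y'\in\Omega$ close enough to $x$,
$$
N'_q(y)\subset\sum_{w\in W',\ wq\in I'(x,q)}N'_{wq}(y').
$$
For $w\in W'$ we have $wq-q=\eps(w\xi-\xi)$, so that $wq\in I'(x,q)$ if and only if $w\xi\in I(x,\xi)$. Using (\ref{compare}) and lifting from $L'$ to $L$, we get
$$
N_\xi(y)\subset N_{I(x,\xi)}(y')+N_J(y').
$$
Finally $J\subset I(x,\xi)$ by (\ref{ball}), since $\xi\notin J$. So $(x,\xi)$ is good, contrary to the choice of $x_k$. This proves lemma \ref{crucial}. \qed

\end{document}
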